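\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fq}{\FF_q}
\newcommand{\T}{\theta}
\newcommand{\ok}{\overline{k}}
\newcommand{\nfk}{\mathfrak{n}}
\newcommand{\mfk}{\mathfrak{m}}
\newcommand{\cfk}{\mathfrak{c}}
\newcommand{\ffk}{\mathfrak{f}}
\newcommand{\pfk}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
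\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\ari}{\mathrm{ari}}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\spc}{\operatorname{sp}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\trdeg}{\operatorname{tr.deg}}

\title[$v$-adic gamma values at algebraic points]{Algebraic Relations among $v$-adic Gamma Values\\ at Algebraic Points over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $v$ be a finite place of $\Fq(\T)$. We determine all algebraic relations among the values of the $v$-adic arithmetic, geometric and two-variable gamma functions when the geometric argument is an arbitrary algebraic element of $A_v$ and the arithmetic argument is rational. They all come from the functional equations and the Gross-Koblitz-Thakur formulas. This contains the $v$-adic Lang-Rohrlich conjecture of Wei, but the main case is that of irrational geometric arguments, where no interpretation by periods is known. We also find all algebraic values of Goss' two-variable function at an algebraic point outside $A$ and an arbitrary $p$-adic integer. The proof runs Mahler's method along an orbit which need not converge and whose height outgrows the accuracy it provides. Its main ingredient is a zero estimate for polynomials of growing degree.
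\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The converse of the Gross-Koblitz formula}

The formula of Gross and Koblitz \cite{GK79} identifies certain products of values of Morita's $p$-adic gamma function with Gauss sums. These products are therefore algebraic, although the functional equations do not predict it. One expects a converse: at rational points, there should be no algebraic relations besides those given by Gauss sums and by the functional equations. This is the $p$-adic form of the Lang-Rohrlich conjecture.

One can ask for more. A gamma function is defined at irrational algebraic points too, and there the functional equations alone should account for every relation. The purpose of this paper is to prove both statements together for the $v$-adic gamma functions of $\Fq[\T]$.

\subsection{\texorpdfstring{$v$}{v}-adic gamma values in positive characteristic}

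Let $A:=\Fq[\T]$, of characteristic $p$, and $k:=\Fq(\T)$. Write $A_+$ for the set of monic polynomials and $A_{+,N}$ for those of degree $N$. Fix a prime $v\in A_{+,d}$, with completions $A_v\subset k_v\subset\CC_v$, and let $\ok$ be the algebraic closure of $k$ in $\CC_v$. Our arguments will range over
$$
\cA:=A_v\cap\ok .
$$
We call $x\in\cA$ \emph{irrational} if $x\notin k$.

\subsubsection{The functions}

Put $x^\flat:=x$ for $x\in A_v^\times$ and $x^\flat:=1$ for $x\in vA_v$. For $x\in A_v$ and $y=\sum y_Nq^N\in\ZZ_p$ with $0\le y_N<q$, the factorials of Goss and Thakur (\cite{Tha91}, \cite[\S9.9]{Gos96}) are
$$
\Pi_v^{\geo}(x,y):=\prod_{N\ge0}\Bigg(\prod_{a\in A_{+,N}}\frac{a^\flat}{(x+a)^\flat}\Bigg)^{y_N},
\qquad
\Pi_v^{\ari}(y):=\prod_{N\ge0}\Bigg(-\prod_{a\in A_{+,N}}a^\flat\Bigg)^{y_N}.
$$
Following \cite{Cha25}, put $\Pi_v(x,y):=\Pi_v^{\geo}(x,y)/\Pi_v^{\ari}(y)$. The corresponding gamma functions are obtained by replacing $y$ with $y-1$ and, when $x$ is present, dividing by $x^\flat$. Thakur's one-variable function is $\Gamma_v^{\geo}(x)=\Pi_v^{\geo}(x,1/(1-q))/x^\flat$.

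\subsubsection{The known relations}\label{sss-relations}

Fix $\nfk\in A_+$ and $\ell\ge1$ with $\nfk\mid v^\ell-1$, and put $f:=d\ell$. Let $\cD$ be the $\QQ$-vector space with basis the symbols
$$
[x,s],\qquad x\in\big((\cA\setminus k)\cup\nfk^{-1}A\big)/A,\quad s\in\ZZ/f\ZZ .
$$
Translating $x$ by an element of $A$ changes only finitely many factors of $\Pi_v(x,y)$. Since $\CC_v^\times/\ok^\times$ is a $\QQ$-vector space, we get a linear map
$$
\Pi:\cD\to\CC_v^\times/\ok^\times,\qquad [x,s]\mapsto\Pi_v\Big(x,\frac{q^s}{1-q^f}\Big)\quad(0\le s<f).
$$
The digits of a rational $y$ are eventually periodic. So any finite set of values of the gamma functions above, at $x\in\cA$ and $y\in\QQ\cap\ZZ_p$, lies in the image of $\Pi$ for suitable $\nfk$ and $\ell$.

Let $\cN\subset\cD$ be spanned by the following elements, taken whenever all their symbols belong to $\cD$:
\begin{align}
&\sum_{\deg\alpha<\deg g}\Big[\frac{x+\alpha}{g},s\Big]-[x,s+\deg g] &&(g\in A_+,\ v\nmid g),\label{eq-mult}\\
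&\sum_{\epsilon\in\Fq^\times}\ \sum_{s\in\ZZ/f\ZZ}[\epsilon x,s],\label{eq-refl}\\
&\sum_{i=0}^{\ell-1}[v^ix,s+di] &&(x\in\nfk^{-1}A).\label{eq-gk}
\end{align}
All of them lie in $\ker\Pi$. For \eqref{eq-mult} and \eqref{eq-refl}, these are the multiplication and reflection formulas \cite[\S4.2]{Cha25}. For \eqref{eq-gk}, it is the Gross-Koblitz-Thakur formula \cite[\S5.1]{Cha25}, which expresses the corresponding product through Chang's geometric Gauss sums and Thakur's arithmetic Gauss sums \cite{Tha88}.

\subsubsection{Earlier work}

At the infinite place, the relations among gamma values at rational points were determined by Anderson-Brownawell-Papanikolas \cite{ABP04} in the geometric case, by Chang-Papanikolas-Thakur-Yu \cite{CPTY10} in the arithmetic case, and by Wei \cite{Wei22} in two variables. Mend\`es France and Yao \cite{MY97} treated individual arithmetic values at arbitrary $p$-adic integers.

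At a finite place, Chang-Wei-Yu \cite{CWY24} settled the arithmetic function at rational points. They report that Adam reached the same conclusion by Mahler's method. Wei \cite{Wei26} recently realized $\Gamma_v^{\geo}(x)$, for $x\in k$, as a crystalline period of a soliton $t$-motive. He formulated the $v$-adic Lang-Rohrlich statement for these values as \cite[Conjecture 6.3.5]{Wei26}.

In all of these works the geometric argument is rational. We know of no published result on the transcendence of $v$-adic gamma values at an irrational algebraic $x$.

\subsection{Main results}

\subsubsection{The algebraic relations}

\begin{thm}\label{thm-main}
For any $\mathbf a_1,\dots,\mathbf a_r\in\cD$, the transcendence degree of $\ok(\Pi(\mathbf a_1),\dots,\Pi(\mathbf a_r))$ over $\ok$ equals the dimension of the span of $\mathbf a_1,\dots,\mathbf a_r$ in $\cD/\cN$.
\end{thm}

The proof gives explicit bases. Here is one consequence at irrational points.

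\begin{cor}\label{cor-irr}
Suppose $q>2$. Let $x_1,\dots,x_r\in\cA\setminus k$ satisfy $x_i\notin k^\times x_j+k$ for $i\ne j$. Then $\Gamma_v^{\geo}(x_1),\dots,\Gamma_v^{\geo}(x_r)$ are algebraically independent over the field generated over $\ok$ by all $v$-adic gamma values at rational arguments.
\end{cor}

For instance, if $q$ is odd and $v=\T$, the values $\Gamma_v^{\geo}(\sqrt{1+\T^i})$ with $i\ge1$ prime to $p$ are algebraically independent. For $q=2$, the reflection formula makes $\Gamma_v^{\geo}$ algebraic on all of $\cA$, so only the two-variable values are of interest.

At rational points, put $\cG:=(A/\nfk)^\times\times\ZZ/f\ZZ$. Call a complex character of $\cG$ \emph{admissible} if it is non-trivial both on $\Fq^\times\times\ZZ/f\ZZ$ and on the element $(v,d)$. Let $\kappa(\nfk,f)$ be the number of admissible characters.

\begin{cor}\label{cor-rat}
The values $\Pi_v(x,y)$ with $x\in\nfk^{-1}A$ and $y\in(q^f-1)^{-1}\ZZ$ generate a field of transcendence degree $\kappa(\nfk,f)$ over $\ok$. For the values $\Gamma_v^{\geo}(x)$ with $x\in\nfk^{-1}A$, the transcendence degree is the number of characters $\chi$ of $(A/\nfk)^\times$ with $\chi|_{\Fq^\times}\ne1$ and $\chi(v)\ne1$. All relations among the latter values come from the one-variable functional equations and Gross-Koblitz-Thakur formula, as conjectured by Wei.
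\end{cor}

\subsubsection{The algebraic values}

For a single value, the arithmetic argument may be arbitrary.

\begin{thm}\label{thm-values}
Let $x\in\cA\setminus A$ and $y\in\ZZ_p$.
\begin{enumerate}
\item If $x\notin k$, then $\Pi_v^{\geo}(x,y)$ is algebraic if and only if $y\in\ZZ_{\ge0}$, or $q=2$ and $y\in\ZZ$.
\item If $x\in k$ and $y\notin\QQ$, then $\Pi_v^{\geo}(x,y)$ is transcendental.
\end{enumerate}
\end{thm}

The remaining case, where $x$ and $y$ are both rational, is decided by the finite criterion of Corollary \ref{cor-criterion}.

\begin{rem}
We do not determine the algebraic relations among several values with arbitrary irrational $y$, and we prove nothing at transcendental $x$. The method depends on the doubly exponential convergence of the products above, so it does not apply to Morita's function.
\end{rem}

\subsection{Strategy of proof}

Thakur \cite[\S8.6]{Tha04} and Chang \cite{Cha25} write the factors of $\Pi_v^{\geo}(x,y)$ in terms of the Carlitz binomials $\Psi_N$. For rational $x$, these are values of Coleman functions along a Frobenius orbit on a curve. For irrational $x$ there is no such curve. We take the numbers $\Psi_n(\xi)$, for finitely many irrational $\xi$, as extra coordinates. They obey a non-linear recursion, and the partial products become a cocycle over it.

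Mahler's method was brought to positive characteristic by Denis \cite{Den06}; see also \cite{Fer18}. Two features put our system outside its usual scope. The new coordinates need not converge in $A_v$. Moreover, the height bound at step $n$ is of order $nq^n$, while the $v$-adic accuracy is only of order $q^n$.

In \S\ref{sec-aux} we show that an algebraic relation among the limits forces the $n$-th point of the orbit onto a hypersurface of degree at most $n^C$. Building the auxiliary polynomial modulo the hypothetical relation is an idea we take from Adamczewski and Faverjon \cite{AF20,AF22}. Because the degree grows with $n$, Zariski density of the orbit would not give a contradiction.

The required zero estimate is proved in \S\ref{sec-zero}. It compares the hypersurfaces at times $n$ and $n+J$, where $J$ is of order $\log n$. In the coordinates $\Psi_n(\xi)$, a stabilizer argument in the style of \cite{Hin88} forces a coset of an additive subgroup. The poles of $\Psi_n(\xi)$ and the Chebotarev theorem rule this out. In the remaining coordinates, the comparison forces a monomial in the cocycles to have a degenerate divisor. In \S\ref{sec-proofs} we identify such monomials with $\cN$.

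\section{Preliminaries}

\subsection{Carlitz binomials}

Put $z_N:=\T^{q^N}$ and $D_N:=\prod_{a\in A_{+,N}}a$, and let
$$
\Psi_N(x):=D_N^{-1}\prod_{a\in A,\ \deg a<N}(x-a),
$$
where $a=0$ is included. This polynomial is $\Fq$-linear, maps $A_v$ into $A_v$, and satisfies $1+\Psi_N(x)=\prod_{a\in A_{+,N}}(1+x/a)$. We use Carlitz's recursions (see \cite[Chapter 3]{Gos96})
\begin{equation}\label{eq-rec}
D_{N+1}=(z_{N+1}-\T)D_N^q,\qquad \Psi_{N+1}=\frac{\Psi_N^q-\Psi_N}{z_{N+1}-\T},
\end{equation}
and the identity $\Psi_N(\T x)=z_N\Psi_N(x)+\Psi_{N-1}(x)$. Iterating the latter gives, for $a\in A$ and $N\ge\deg a$,
\begin{equation}\label{eq-leibniz}
\Psi_N(ax)=\sum_{i=0}^{\deg a}\Delta_{a,i}(z_{N-i})\Psi_{N-i}(x).
\end{equation}
Here $\Delta_{a,i}(z)\in\Fq[z]$ is the divided difference of $a$ at the nodes $z,z^q,\dots,z^{q^i}$. We have $\Delta_{v,d}=1$. If $i<d$ and $z$ is a root of $v$, the nodes are distinct roots of $v$. Hence $v(z)$ divides $\Delta_{v,i}(z)$ for $i<d$.

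For $x\in k$, let $\langle x\rangle$ be the element of $x+A$ of negative degree. For $\mfk\in A_+$, let $\cO_\mfk=A[\lambda]$ be the ring of integers of the $\mfk$-th cyclotomic function field. We need the following consequence of \cite[Theorem 5.4.4]{ABP04}; see \cite[\S2.3]{Cha25} for this form.

\begin{thm}\label{thm-abp}
For each $x\in\mfk^{-1}A$ there are finitely many $c_i\in\cO_\mfk$ and $b_i\in\cO_\mfk[1/\mfk]$ such that $\Psi_N(\langle x\rangle)=\sum_ic_ib_i^{q^N}$ for all $N\ge0$.
\end{thm}

\subsection{Gamma products}

For $x\in\cA\setminus A$, write $x=x_0+vx'$ with $x_0\in A$, $\deg x_0<d$ and $x'\in\cA$. For $N>d$, put
$$
u_N(x):=\prod_{a\in A_{+,N}}\frac{a^\flat}{(x+a)^\flat}.
$$
The $a\in A_{+,N}$ with $v\mid x+a$ are the $va'-x_0$ with $a'\in A_{+,N-d}$. Also $\Psi_N(x)=\Psi_N(vx')$. So \eqref{eq-leibniz} gives
\begin{equation}\label{eq-u}
u_N(x)^{-1}=\frac{1+\Psi_N(x)}{1+\Psi_{N-d}(x')}
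=1+\sum_{i=0}^{d-1}\Delta_{v,i}(z_{N-i})\frac{\Psi_{N-i}(x')}{1+\Psi_{N-d}(x')}.
\end{equation}
To include the arithmetic function, we make the special convention
$$
u_N(0):=\frac{z_{N-d}-\T}{z_N-\T}.
$$
Indeed, $\delta_N:=-\prod_{a\in A_{+,N}}a^\flat$ equals $-D_N/(v^{q^{N-d}}D_{N-d})$, so that $u_N(0)=\delta_{N-1}^q/\delta_N$.

\begin{defn}
Let $S$ be a finite subset of $(\cA\setminus A)\cup\{0\}$. An \emph{exponent function} is a bounded map $e:S\times\ZZ\to\ZZ$. Its \emph{gamma product} is
$$
\gamma(e):=\prod_{N>d}\ \prod_{x\in S}u_N(x)^{e(x,N)}\in A_v^\times .
$$
\end{defn}

Let $e_{x,s}$ be the indicator function of $\{x\}\times(s+f\ZZ)$. Modulo $\ok^\times$ we have
\begin{equation}\label{eq-dictionary}
\gamma(e_{x,s})=\Pi([x,s]-[0,s])\quad(x\ne0),\qquad \gamma(e_{0,s})=\Pi([0,s]-q[0,s-1]).
\end{equation}

\begin{defn}
Write $x\approx\tilde x$ if $x\in g\tilde x+k$ for some $g\in k^\times$ with $\ord_v g=0$. A family $x_1,\dots,x_b$ in $\cA\setminus k$ is \emph{reduced} if $x_i\approx x_j$ and $i\ne j$ imply $x_i-x_j\in k\setminus A$.
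\end{defn}

\subsection{Orders at large primes}

For $x\in k\setminus A$, put $\one(x,j):=1$ if $\langle x\rangle$ has leading coefficient $1$ and degree $j$, and $\one(x,j):=0$ otherwise. Put $\one(0,0):=1$ and $\one(0,j):=0$ for $j\ne0$. Below, inverses are taken modulo the denominator of $x$.

\begin{lem}\label{lem-ord}
Let $x\in(k\cap A_v)\setminus A$ or $x=0$. For large $N$ and every prime $\wp\in A_+$ of degree $m>2N/3$,
$$
\ord_\wp u_N(x)^{-1}=\one(\wp^{-1}x,N-m)-\one(\wp^{-1}v^{-1}x,N-m-d).
$$
\end{lem}

\begin{proof}
The case $x=0$ is clear, since $z_N-\T$ is the product of the primes of degree dividing $N$. Let $x\ne0$. For $a\in A_{+,N}$, neither $a$ nor $x+a$ is divisible by $\wp^2$. If $m\le N$, each of them is divisible by $\wp$ for exactly $q^{N-m}$ values of $a$. If $m>N$, then $\wp\nmid a$, and $\wp\mid x+a$ means that $(x+a)/\wp=\langle\wp^{-1}x\rangle$. In both cases $\ord_\wp(1+\Psi_N(x))=\one(\wp^{-1}x,N-m)$. Now use \eqref{eq-u} and $x'\equiv v^{-1}x\pmod A$.
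\end{proof}

Accordingly, suppose $e$ is supported on $S\cap k$. For $a\in A$ prime to the denominators in $S\cap k$ and $j\in\ZZ$, define the finite sum
\begin{equation}\label{eq-partial}
\partial e(a,j):=\sum_{x,N}e(x,N)\big(\one(ax,N+j)-\one(av^{-1}x,N+j-d)\big).
\end{equation}

\section{The orbit and the auxiliary polynomial}\label{sec-aux}

In this section and the next we fix $S$ and exponent functions $e_1,\dots,e_r$. The letter $c$ denotes positive constants which depend only on these data and may change from line to line.

\subsection{A difference system}

\subsubsection{Coordinates}

Let $\cM\subset\cA$ be the $A$-module generated by $1$ and the $x'$ for $0\ne x\in S$. It contains $S$. We have $\cM\cap k=\mfk^{-1}A$ for some $\mfk\in A_+$ prime to $v$, and the quotient is free. Thus
$$
\cM=\mfk^{-1}A\oplus A\xi_1\oplus\dots\oplus A\xi_\rho,
$$
with $1,\xi_1,\dots,\xi_\rho$ linearly independent over $k$. For $x\in\cM$, let $x(T)\in k[T_1,\dots,T_\rho]$ be obtained by replacing $\xi_i$ with $T_i$. The $\xi_i$ lie in $k_v$, so they are separable over $k$. Fix a finite Galois extension $K/k$ containing them.

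Put $\cC:=\cO_\mfk\otimes_{\Fq}\cO_\mfk$, $t:=\T\otimes1$ and $z:=1\otimes\T$. The cyclotomic field has constant field $\Fq$, so $\cC$ is a domain. It is free of finite rank over $\Fq[t,z]$. Let $\cR:=\cC[w_1,\dots,w_\rho]$, and let $\cR^\circ$ be obtained from $\cR$ by inverting $\mfk(z)$ and all $z^{q^i}-t$ with $i\ge0$. Define an injective endomorphism $\sigma$ of $\cR^\circ$ by
$$
\sigma(a\otimes b)=a\otimes b^q,\qquad\sigma w_i=\frac{w_i^q-w_i}{z^q-t}.
$$
For $n\ge1$, define $\spc_n:\cR^\circ\to\ok[T_1,\dots,T_\rho]$ by
$$
\spc_n(a\otimes b)=ab^{q^n},\qquad\spc_n(w_i)=\Psi_n(T_i).
$$
Let $\ev_n$ be $\spc_n$ followed by $T_i\mapsto\xi_i$, and put $\bw_n:=(\Psi_n(\xi_i))_i$. By \eqref{eq-rec}, $\spc_n\circ\,\sigma=\spc_{n+1}$.

\subsubsection{The cocycle}

Let $h\ge d$ be at least the degree of every coefficient of a variable $T_i$ in any $x(T)$, $x\in S$.

\begin{lem}\label{lem-U}
For each $x\in S$ there is $U_x\in1+v(z)\cR^\circ$ such that $\ev_n(U_x)=u_{n+h}(x)^{-1}$ for all large $n$. If $x\notin k$, then $\spc_n(U_x)$ is a non-zero constant multiple of
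$$
\prod_{a\in A_{+,n+h},\ v\nmid x+a}(x(T)+a).
$$
If $x\in k$, then $U_x$ does not involve $w$.
\end{lem}

\begin{proof}
For $x=0$, take $U_0=(z^{q^h}-t)/(z^{q^{h-d}}-t)$. Let $x\ne0$. By \eqref{eq-leibniz} and Theorem \ref{thm-abp}, there is $W_0\in\cR^\circ$ with $\spc_n(W_0)=\Psi_{n+h-d}(x'(T))$ for large $n$. Put $W_{i+1}:=(W_i^q-W_i)/(z^{q^{h-d+i+1}}-t)$. Every $W_i$ with $i\ge1$ is divisible by $1+W_0$, so we may set
$$
U_x:=1+\sum_{i=0}^{d-1}\Delta_{v,i}(z^{q^{h-i}})\frac{W_{d-i}}{1+W_0}.
$$
The assertions follow from \eqref{eq-u}, whose derivation applies equally to $x(T)=x_0+vx'(T)$.
\end{proof}

For an exponent function $e$, put
$$
Y_n(e):=\prod_{d<N<n+h}\ \prod_{x\in S}u_N(x)^{e(x,N)},\qquad
\alpha_{n,J}(e):=\prod_{i=0}^{J-1}\prod_{x\in S}(\sigma^iU_x)^{-e(x,n+h+i)} .
$$
Then $Y_{n+J}(e)=Y_n(e)\ev_n(\alpha_{n,J}(e))$ for large $n$.

Let $f_0$ be $d$ times the order of $v$ modulo $\mfk$. \emph{From now on, $n$ denotes a large multiple of $f_0$.}

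\begin{defn}
For $0\le j\le\rho+r$, let $Z_n^{(j)}$ be the point consisting of $\T$, $z_n$ and the first $j$ of
$$
\Psi_n(\xi_1),\dots,\Psi_n(\xi_\rho),\ Y_n(e_1),\dots,Y_n(e_r).
$$
We use $t,z,w_i,Y_i$ as the corresponding variables. A \emph{relation} for $Z_n^{(j)}$ is a non-zero polynomial over $\Fq$ vanishing there. The point is \emph{$B$-free} if it has no relation of total degree at most $B$.
\end{defn}

Note that $Z_n^{(0)}$ is $B$-free whenever $B<q^n$.

\subsection{Expansion of the tails}

Put $\FF':=\FF_{q^{f_0}}$. Inside $\CC_v$ we have $\cO_\mfk[1/\mfk]\subset\FF'[\![v]\!]$. If $b=\hat b(v)$ with $\hat b\in\FF'[\![\zeta]\!]$, then $b^{q^n}=\hat b(v^{q^n})$. Let $\cB:=\FF'[\T,\lambda,1/v][w_1,\dots,w_\rho]$, filtered by the total degree in these generators.

The rule $a\otimes b\mapsto a\hat b$ extends to a homomorphism $\cR^\circ\to\cB[\![\zeta]\!]$. This is because the constant term of the image of $z^{q^i}-t$ divides $v$ in $\FF'[\T]$. It sends $v(z)$ to $\zeta$, and $\ev_n$ is recovered by putting $\zeta=v^{q^n}$ and $w=\bw_n$.

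Say that $\sum g_m\zeta^m$ has \emph{slope} $c$ if $\deg g_m\le cm$ for all $m$. The series of slope $c$ form a $\zeta$-adically closed ring, in which series with constant term $1$ are units. For such a series $\ord_v g_m(\bw_n)\ge-cm$. So evaluation at $(v^{q^n},\bw_n)$ is a continuous homomorphism when $q^n>c$.

\begin{lem}\label{lem-tail}
There are series $R_{n,i}\in\cB[\![\zeta]\!]$, of slope $c$ independent of $n$, such that $Y_n(e_i)=\gamma(e_i)R_{n,i}(v^{q^n},\bw_n)$.
\end{lem}

\begin{proof}
Write $U_x=1+v(z)V_x$, so that $\sigma^jU_x=1+v(z)^{q^j}\sigma^jV_x$. Each $\sigma^jw_i$ is a polynomial of degree at most $2q^j$ in $w_i$ and the $(z^{q^l}-t)^{-1}$. The coefficient of $\zeta^m$ in the expansion of $(z^{q^l}-t)^{-1}$ has degree at most $d(m+1)$, whatever $l$ is. Hence the coefficient of $\zeta^m$ in $\sigma^jV_x$ has degree at most $c(m+q^j)$.

It follows that $\sigma^jU_x$ expands to a series of slope $c$, independent of $j$, which is $1$ modulo $\zeta^{q^j}$. Take for $R_{n,i}$ the limit of the expansions of $\alpha_{n,J}(e_i)^{-1}$ as $J\to\infty$.
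\end{proof}

\subsection{The auxiliary polynomial}

\begin{prop}\label{prop-aux}
If $\gamma(e_1),\dots,\gamma(e_r)$ are algebraically dependent over $\ok$, then $Z_n^{(\rho+r)}$ has a relation of degree at most $n^{2\rho+6}$ for all large $n$.
\end{prop}

\begin{proof}
Put $\gamma_i:=\gamma(e_i)$, and choose a non-zero $Q\in\Fq[t,Y_1,\dots,Y_r]$ with $Q(\T,\gamma)=0$. The constants $c$ may now depend on $Q$. Put $L:=n^{2\rho+5}$ and $M:=n^2L$.

The polynomials $P\in\Fq[t,z,w,Y]$ of degree less than $L$ in each variable form a space of dimension $L^{2+\rho+r}$. Substituting $t=\T$, the expansion of $z$, and $Y_i=\gamma_iR_{n,i}$ turns $P$ into a series $\sum_mE_m\zeta^m$ with $E_m\in\CC_v[w]$.

Let $m<M$. Then $\deg E_m\le cM$. After multiplication by a fixed power $v^{\lceil cM\rceil}$, the coefficients of $E_m$ lie in the $\FF'$-span of
$$
\lambda^b\T^a\gamma_1^{\nu_1}\cdots\gamma_r^{\nu_r},\qquad 0\le b<[k(\lambda):k],\quad0\le a\le cM,\quad0\le\nu_i<L .
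$$
Counting polynomials modulo multiples of $Q$ shows that this span has dimension at most $c(L^r+ML^{r-1})\le cML^{r-1}$. So the vanishing of $E_0,\dots,E_{M-1}$ imposes at most
$$
cM\cdot M^\rho\cdot ML^{r-1}=cL^{2+\rho+r}/n
$$
linear conditions over $\Fq$. For large $n$ we can satisfy them with $P\ne0$.

The $\gamma_i$ are units, so $\ord_vE_m(\bw_n)\ge-cm$ for all $m$. By Lemma \ref{lem-tail}, the element $\eta:=P(Z_n^{(\rho+r)})\in K$ satisfies
$$
\ord_v\eta\ge M(q^n-c).
$$
On the other hand, measure heights in $K$ by the degree of the polar divisor. For fixed $x$ and $\deg a\le N$, the element $x+a$ has height at most $c(N+1)$. So every coordinate of $Z_n^{(\rho+r)}$ has height at most $cnq^n$, and $\eta$ has height at most $cLnq^n$. If $\eta\ne0$, this gives $\ord_v\eta\le cLnq^n$. Since $M=n^2L$, we conclude that $\eta=0$ for large $n$.
\end{proof}

\section{Zero estimates}\label{sec-zero}

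\subsection{Comparing two times}

We filter $\cR[Y]$ by the total degree in $t$, $z$, $\lambda\otimes1$, $1\otimes\lambda$, $w$ and $Y$. We extend $\ev_n$ by $Y_i\mapsto Y_n(e_i)$.

\begin{lem}\label{lem-res}
There is a constant $c_1$ with the following property. Let $j\ge1$, and let $J$ be a positive multiple of $f_0$. Let $P$ and $P'$ be relations of degree at most $B$ for $Z_n^{(j)}$ and $Z_{n+J}^{(j)}$. Let $P^\sharp$ be obtained from $P'$ by applying $\sigma^J$ to $t,z,w$ and replacing $Y_i$ with $\alpha_{n,J}(e_i)Y_i$.

If $Z_n^{(j-1)}$ is $c_1^JB^2$-free, then $P$ and $P^\sharp$ both involve the last variable, and their resultant in that variable is zero.
\end{lem}

\begin{proof}
Clearing denominators in $P^\sharp$ gives a non-zero polynomial over $\cC$, in the same variables, of degree at most $c^JB$ and killed by $\ev_n$. Its resultant with $P$ is killed by $\ev_n$ and has degree at most $2c^JB^2$. So if the lemma fails, $\ev_n$ kills a non-zero polynomial over $\cC$ of at most this degree which does not involve the last variable. Its norm from $\cC$ to $\Fq[t,z]$ is a non-zero multiple of it, and the norm multiplies degrees by at most a constant. This norm is a relation for $Z_n^{(j-1)}$, a contradiction.
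\end{proof}

\subsection{The Carlitz binomials of irrational elements}

In this subsection $1\le j\le\rho$, and $\xi$, $w$, $\bw_n$ denote vectors with $j$ entries. For a non-zero polynomial $G$, write $G^{\tp}$ for its homogeneous part of highest degree.

\subsubsection{Poles}

\begin{lem}\label{lem-poles}
Fix $C\ge1$ and let $n$ be large. Let $P$ be a relation for $Z_n^{(j)}$ of degree at most $B:=(2n)^C$. Let $G\in\ok[w]$ be a factor of $\overline P:=P(\T,z_n,w)$ with $G(\bw_n)=0$. Then $G^{\tp}$ is not a power of a linear form.
\end{lem}

\begin{proof}
Note that $\overline P\ne0$, as $B<q^n$. The matrix $(\tau\xi_i)$, with $\tau\in\Gal(K/k)$, $0\le i\le j$ and $\xi_0=1$, has rank $j+1$. So the vectors $\xi-\tau^{-1}\xi$ span $\ok^j$, and so do their coordinatewise $q^n$-th powers. If the lemma fails, there is therefore a $\tau$ such that
$$
G^{\tp}(\delta^{q^n})\ne0,\qquad\delta:=\xi-\tau^{-1}\xi .
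$$

Write $\overline P=GH$. The homogeneous part of lowest degree of $\overline P^{\tp}(\delta^{q^n}+w)$ is $G^{\tp}(\delta^{q^n})$ times that of $H^{\tp}(\delta^{q^n}+w)$. Let $\eta$ be one of its non-zero coefficients. It has the form
\begin{equation}\label{eq-eta}
\eta=\sum_{i\le B}\T^ig_i^{q^n},
\end{equation}
where the $g_i\in\Fq[\T,\delta]$ have degree at most $B$, hence height at most $cB$. Fix $i_0$ with $g_{i_0}\ne0$.

Let $\pfk$ be an unramified place of $K$ with Frobenius $\tau$, above a prime of $A$ of degree $m<n$. Assume that all conjugates of the $\xi_i$ are integral at $\pfk$. Put $X_N:=D_N\Psi_N(\xi)$. Then
$$
X_m\equiv\xi^{q^m}-\xi\equiv\delta^{q^m}\pmod\pfk .
$$
By \eqref{eq-rec}, $X_{N+1}=X_N^q-D_N^{q-1}X_N$, and $\ord_\pfk D_N\ge q^{N-m}$ for $N\ge m$. Induction on $N$ gives
$$
D_n\bw_n\equiv\delta^{q^n}\quad\text{and}\quad D_n\equiv0\pmod{\pfk^{q^{n-m-1}}}.
$$

Extend $\ord_\pfk$ to $\ok$, and to polynomials by taking the minimum over the coefficients. Multiplying $G(\bw_n)=0$ by $D_n^{\deg G}$ yields
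$$
\ord_\pfk G^{\tp}(\delta^{q^n})\ge\ord_\pfk G+q^{n-m-1}.
$$
By Gauss' lemma, $\ord_\pfk G+\ord_\pfk H=\ord_\pfk\overline P\ge0$. Hence $\ord_\pfk\eta\ge q^{n-m-1}$.

In the completion at $\pfk$, each $g_i^{q^n}$ is congruent to a constant modulo $\pfk^{q^n}$. If $g_{i_0}$ is a unit at $\pfk$, then by \eqref{eq-eta} the element $\eta$ is congruent to a non-zero polynomial in $\T$ of degree at most $B$ with constant coefficients. This gives $\ord_\pfk\eta\le B$. Consequently, if $q^{n-m-1}>B$, every such $\pfk$ is a zero of $g_{i_0}$.

By the Chebotarev theorem \cite[Proposition 6.4.8]{FJ08}, for all large $m$ in a suitable arithmetic progression, these places have total degree at least $q^m/c$. Choose such an $m$ with $B^2\le q^m\le cB^2$. Then $q^{n-m-1}>B$ for large $n$, and $g_{i_0}$ has more zeros than its height allows.
\end{proof}

\subsubsection{Freeness}

\begin{prop}\label{prop-base}
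For every $C$ and every $0\le j\le\rho$, the point $Z_n^{(j)}$ is $n^C$-free for infinitely many $n$. If $j\le1$, this holds for all large $n$.
\end{prop}

\begin{proof}
The case $j=0$ was noted above. The case $j=1$ is Lemma \ref{lem-poles}, since every form in one variable is a power of a linear form. Let $j\ge2$, assume the result for $j-1$, and suppose that it fails for $j$ and some $C\ge1$.

Put $B:=(2n)^C$, and let $J$ be the least multiple of $f_0$ with $q^J>B^{j+1}$. For all large $n$ there are relations $P$, $P'$ of degree at most $B$ for $Z_n^{(j)}$, $Z_{n+J}^{(j)}$. We may take $P$ irreducible. As $c_1^JB^2$ is bounded by a fixed power of $n$, we can choose a large $n$ to which Lemma \ref{lem-res} applies. Then $P$ divides $P^\sharp$ in $\Fq(t,z)[w]$, with a quotient whose denominator is a product of factors $z^{q^i}-t$.

Specializing $(t,z)$ to $(\T,z_n)$ shows that $\overline P$ divides the non-zero polynomial
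$$
P'(\T,z_{n+J},\phi(w_1),\dots,\phi(w_j)).
$$
Here $\phi$ is the separable additive polynomial of degree $q^J$ with $\phi\circ\Psi_n=\Psi_{n+J}$. The displayed polynomial has degree at most $Bq^J$. It is invariant under translation by $\cK^j$, where $\cK:=\ker\phi$ has $q^J$ elements.

Let $G$ be an irreducible factor of $\overline P$ over $\ok$ with $G(\bw_n)=0$. Let $\Sigma\subset\ok^j$ be the group of translations preserving $\{G=0\}$. This hypersurface has at most $Bq^J$ distinct translates under $\cK^j$, so
$$
\#(\Sigma\cap\cK^j)\ge q^{J(j-1)}/B .
$$
The group $\Sigma$ is an intersection of translates of $\{G=0\}$. By B\'ezout's inequality, the degrees of its components add up to at most $B^j$. If $\dim\Sigma\le j-2$, slicing by coordinate hyperplanes gives $\#(\Sigma\cap\cK^j)\le B^jq^{J(j-2)}$, contrary to the choice of $J$. Thus $\{G=0\}=\bw_n+\Sigma^0$, where $\Sigma^0$ is the identity component.

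The polynomial $G_0(w):=G(\bw_n+w)$ is irreducible, has zero set $\Sigma^0$, and is invariant under $\Sigma^0$. For fixed $w'$, the polynomial $G_0(w+w')-G_0(w)-G_0(w')$ vanishes on $\Sigma^0$ and has degree less than $\deg G_0$. So it is zero, and $G_0$ is additive. Hence $G_0$ is a linear combination of the $w_i^{p^l}$, and $G^{\tp}$ is a power of a linear form. This contradicts Lemma \ref{lem-poles}.
\end{proof}

\subsection{The partial products}

We now assume that
\begin{equation}\label{eq-S}
S\setminus k=\{\epsilon x_i\mid\epsilon\in\Fq^\times,\ 1\le i\le b\}\quad\text{for a reduced family }x_1,\dots,x_b .
\end{equation}

\begin{prop}\label{prop-fibre}
Fix $C\ge1$ and $1\le j\le r$. Put $B:=(2n)^C$, and let $J$ be the least multiple of $f_0$ with $q^J\ge B^9$. Let $I_n$ be the set of integers in $[n+J/3,\,n+2J/3]$. There is a constant $C'$ such that the following holds for large $n$.

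Suppose that $Z_n^{(\rho+j-1)}$ is $n^{C'}$-free, while neither $Z_n^{(\rho+j)}$ nor $Z_{n+J}^{(\rho+j)}$ is $B$-free. Then for some non-zero $\nu\in\ZZ^j$, the function $e:=\sum_{i\le j}\nu_ie_i$ has these properties.
\begin{enumerate}
\item[(I)] For each $i$, the value $e(\epsilon x_i,N)$ is independent of $(\epsilon,N)\in\Fq^\times\times I_n$.
\item[(II)] If $e$ is supported on $S\cap k$, then $\partial e(a,-m)=0$ for all $a\in(A/\mfk)^\times$ and $m\in I_n$.
\end{enumerate}
\end{prop}

We first find $\nu$, and then prove (I) and (II) by two different specializations.

\subsubsection{The choice of \texorpdfstring{$\nu$}{nu}}

Choose $C'$ with $n^{C'}\ge c_1^JB^2$ for large $n$. Take relations $P$, $P'$ of degree at most $B$ at the two times. The $Y_n(e_i)$ are non-zero, so we may assume that no $Y_i$ divides $P$. By Lemma \ref{lem-res} and Gauss' lemma, $P$ and $P^\sharp$ have a non-constant common factor $G$ in $\operatorname{Frac}(\cR)[Y_1,\dots,Y_j]$. It is not a monomial.

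Let $\nu$ be the primitive direction of an edge of the Newton polytope of $G$. Then $|\nu_i|\le B$. Choose a real linear form which attains its minimum on the polytope exactly along this edge, and whose kernel meets $\ZZ^j$ in $\ZZ\nu$. The initial forms of $G$, $P$ and $P^\sharp$ are then monomials times polynomials in $X=Y^\nu$. That of $G$ divides the other two and has a non-zero root $X$.

We obtain $P_0,P_1\in\Fq[t,z,w][X]$, with non-zero constant terms in $X$, such that
\begin{equation}\label{eq-common}
P_0(X)\ \text{ and }\ (\sigma^JP_1)(\alpha X)\ \text{ have a common root},\qquad\alpha:=\alpha_{n,J}(e).
\end{equation}
Both have degree at most $B$ in $X$, and their coefficients have degree at most $B$. Statement \eqref{eq-common} is the vanishing of a resultant. It therefore survives any specialization under which $\alpha$ stays finite and non-zero and no non-zero coefficient vanishes.

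\subsubsection{Proof of \textup{(I)}}

Apply $\spc_n$. Since $B<q^n$, no non-zero coefficient vanishes. Let $F\in\ok(T)^\times$ be the image of $\alpha$, and let $P_0^*$, $P_1^*$ be the images of $P_0$, $\sigma^JP_1$. The coefficients of $P_0^*$ are polynomials in $T$ of degree at most $Bq^n$. Those of $P_1^*$ are polynomials in the $\Psi_{n+J}(T_l)$.

Let $g\in\ok(T)[X]$ be a monic irreducible common factor of $P_0^*(X)$ and $P_1^*(FX)$, of degree $s\ge1$. The element $g(0)$ is a unit along every prime divisor of $\ok[T]$ which divides neither extreme coefficient of $P_0^*$. So it has a zero or a pole along at most $2Bq^n$ prime divisors. Moreover, $F^sg(X/F)$ is a monic irreducible factor of $P_1^*$, with constant term $F^sg(0)$.

Fix $i$, and let $T_l$ occur in $x_i(T)$ with coefficient $a_l\ne0$. The group $\{\beta\in vA\mid\deg\beta<n+J\}$ acts by $T_l\mapsto T_l+\beta$. It fixes $P_1^*$, so it permutes the monic irreducible factors of $P_1^*$, of which there are at most $B$. The stabilizer of $F^sg(X/F)$ thus has order at least $q^{n+J-d}/B$, and contains an element $\beta$ with $\deg\beta>n+3J/4$.

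Let $F^\beta$ be the translate of $F$ by this element. Since $F^sg(0)$ is invariant, $F^\beta/F$ has a zero or a pole along at most $4Bq^n$ prime divisors.

Now let $a\in A$ satisfy $v\nmid x_i+a$ and $n+h\le\deg a<n+h+J$, and write $\sgn a$ for its leading coefficient. We claim that the order of $F$ along $x_i(T)+a=0$ is
\begin{equation}\label{eq-mu}
\mu(a)=-e\big((\sgn a)^{-1}x_i,\deg a\big).
\end{equation}
By Lemma \ref{lem-U}, the linear factors occurring in $F$ are of the form $\epsilon x_{i'}(T)+a'$, with $a'$ monic and $v\nmid\epsilon x_{i'}+a'$. Suppose that $x_i(T)+a=g_0(\epsilon x_{i'}(T)+a')$ with $g_0\in k^\times$. Putting $T=\xi$ gives $\ord_vg_0=0$, so $x_i\approx x_{i'}$ and $x_i-x_{i'}\in k$. As $x_{i'}$ is irrational, $g_0\epsilon=1$. Then $x_i-x_{i'}\in A$, so $i=i'$ and $a'=\epsilon a$. This proves \eqref{eq-mu}.

The order of $F^\beta$ along the same hyperplane is $\mu(a-a_l\beta)$. If $\deg a\in I_n$, then $a-a_l\beta$ has the sign and degree of $-a_l\beta$, and this degree is less than $n+h+J$. It is also congruent to $a$ modulo $v$. So this order is a number $\mu_0$ independent of $a$.

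For each $\epsilon\in\Fq^\times$ and $N\in I_n$, at least $q^N/2>4Bq^n$ polynomials $a$ of sign $\epsilon^{-1}$ and degree $N$ satisfy $v\nmid x_i+a$. For one of them, $F^\beta/F$ has order zero along $x_i(T)+a=0$. Hence $e(\epsilon x_i,N)=-\mu_0$.\qed

\subsubsection{Proof of \textup{(II)}}

Now $\alpha$ does not involve $w$. Fix $a$ and $m=n+m_1\in I_n$. Let $n'$ be very large compared with all the data chosen so far. Specialize $\cC$ by $\ev_{n'}$, keeping the variables $w$. Let $\wp\equiv a^{-1}\pmod\mfk$ be a monic prime of degree $n'+m_1$. By Dirichlet's theorem \cite[Chapter 4]{Ros02}, the number of choices for $\wp$ tends to infinity with $n'$.

Let $g(t,z)\ne0$ be the coefficient of a monomial in $w$ and $X$ in $P_0$ or $P_1$. Modulo $\wp$ we have
$$
g(\T,z_{n'})\equiv g(z_{n'}^{q^{m_1}},z_{n'}),\qquad g(\T,z_{n'+J})\equiv g(\T,\T^{q^{J-m_1}}).
$$
Both $q^{m_1}$ and $q^{J-m_1}$ are at least $B^3$. So $g(X^{q^{m_1}},X)$ and $g(X,X^{q^{J-m_1}})$ are non-zero polynomials, independent of $n'$. The residue of $z_{n'}$ has the same minimal polynomial $\wp$ as that of $\T$. Hence we can choose $\wp$ so that all the elements $g(\T,z_{n'})$ and $g(\T,z_{n'+J})$ are units at $\wp$.

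Extend $\ord_\wp$ to $\ok$, then to $\ok(w)$ as a Gauss valuation, and then to an algebraic closure. All non-zero coefficients of the specialized $P_0$ are units. So its roots have order zero.

The image of $\sigma^Jw_i$ is $\phi(w_i)$, where $\phi\circ\Psi_{n'}=\Psi_{n'+J}$. Among the denominators $z_{n'+l}-\T$ with $1\le l\le J$, only the one with $l=m_1$ is divisible by $\wp$, and it is divisible exactly once. Put $Q:=q^{J-m_1}$. By \eqref{eq-rec}, $\wp^Q\phi$ has integral coefficients and a unit leading coefficient.

A non-zero coefficient of $P_1$, of degree $s$ in $w$, therefore specializes under $\sigma^J$ to an element of order exactly $-sQ$. By the Newton polygon, the order of any root of the specialized $\sigma^JP_1$ is either zero or at least $Q/B\ge B^2$ in absolute value. By \eqref{eq-common}, the same is true of $\ord_\wp\ev_{n'}(\alpha)$.

On the other hand, Lemma \ref{lem-ord} gives $\ord_\wp\ev_{n'}(\alpha)=-\partial e(a,-m)$. Indeed, the terms contributing to $\partial e(a,-m)$ have $|N-m|\le c$, so they all occur in $\alpha$. This number is at most $cB$ in absolute value. It is therefore zero for large $n$. This completes the proof of Proposition \ref{prop-fibre}.\qed

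\section{The algebraic relations and the algebraic values}\label{sec-proofs}

\subsection{Periodic exponents}

\begin{thm}\label{thm-indep}
Assume \eqref{eq-S}. Let $e_1,\dots,e_r$ be exponent functions which are periodic in $N$, each supported either on $S\setminus k$ or on $S\cap k$. Suppose that
\begin{enumerate}
\item no non-trivial linear combination of those supported on $S\setminus k$ is constant on each set $\Fq^\times x_i\times\ZZ$;
\item those supported on $S\cap k$ have linearly independent images under $\partial$.
\end{enumerate}
Then $\gamma(e_1),\dots,\gamma(e_r)$ are algebraically independent over $\ok$.
\end{thm}

\begin{proof}
We show by induction on $j$ that, for every $C$, the point $Z_n^{(\rho+j)}$ is $n^C$-free for infinitely many $n$. For $j=r$, Proposition \ref{prop-aux} then gives the theorem. The case $j=0$ is Proposition \ref{prop-base}.

Suppose that the assertion holds for $j-1$ and fails for $j$. Then the hypotheses of Proposition \ref{prop-fibre} hold, for some $C$, at arbitrarily large $n$. We may assume that $I_n$ contains a full common period. By (I) and hypothesis (1), the entries of $\nu$ belonging to functions supported on $S\setminus k$ vanish. By (II) and hypothesis (2), so do the others. This contradicts $\nu\ne0$.
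\end{proof}

\subsection{The distribution relations}

We return to the notation of \S\ref{sss-relations}. Let $\cD^{\rat}\subset\cD$ be spanned by the symbols with $x\in\nfk^{-1}A$, and put $\cN^{\rat}:=\cN\cap\cD^{\rat}$.

\subsubsection{Irrational arguments}

\begin{lem}\label{lem-reduce}
Given finitely many symbols $[x,s]$ with $x\notin k$, there is a reduced family $x_1,\dots,x_b$ such that, modulo $\cN$, they lie in the span of the $[\epsilon x_i,s]$ with $(\epsilon,s)\ne(1,0)$.
\end{lem}

\begin{proof}
Treat each $\approx$-class separately, and choose $\xi$ in it. Write each given argument in this class as $x=\epsilon g\xi+x^*$. Here $\epsilon\in\Fq^\times$, $x^*\in k$, and $g$ is a quotient of monic polynomials prime to $v$. Choose $g_1\in A_+$ prime to $v$ such that $g_1g\in A$ for all these $g$.

Applying \eqref{eq-mult} with modulus $g_1g$ replaces $x$ by arguments in $\cA\cap\epsilon(\xi/g_1+k)$. Representatives modulo $A$ of the elements of $\xi/g_1+k$ which occur, over all classes, form a reduced family. Finally, \eqref{eq-refl} eliminates the symbols $[x_i,0]$.
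\end{proof}

\subsubsection{Rational arguments}

The group $\cG$ acts on $\cD^{\rat}$ by $(a,j)[x,s]=[ax,s+j]$, and preserves $\cN^{\rat}$. The first half of the next lemma is Kubert's argument for the universal distribution \cite{Kub79}.

\begin{lem}\label{lem-rank}
\textup{(1)} Only admissible characters occur in $(\cD^{\rat}/\cN^{\rat})\otimes\CC$, each at most once.

\textup{(2)} The functions $\partial e_{x,s}$ on $\cG$, for $x\in\nfk^{-1}A$ of negative degree or zero and $s\in\ZZ/f\ZZ$, span a space of dimension at least $\kappa(\nfk,f)$.
\end{lem}

\begin{proof}
Write a character of $\cG$ as $\chi(a,j)=\chi_1(a)u^j$, and let $\ffk$ be the conductor of $\chi_1$.

(1) The $\chi$-part of $\cD^{\rat}\otimes\CC$ is spanned by the elements
$$
E_\cfk:=\sum_{a\in(A/\cfk)^\times}\ \sum_{s\in\ZZ/f\ZZ}\overline\chi(a,s)[a/\cfk,s],\qquad\ffk\mid\cfk\mid\nfk .
$$
Let $g$ be a prime with $g\cfk\mid\nfk$. By \eqref{eq-mult}, the sum of $[a'/(g\cfk),s]$ over all $a'$ modulo $g\cfk$ with $a'\equiv a\pmod\cfk$ is congruent to $[a/\cfk,s+\deg g]$. If $g\mid\cfk$, all these $a'$ are prime to $g$. Otherwise exactly one is not, and it contributes $[ag^{-1}/\cfk,s]$. In both cases $E_{g\cfk}$ is a multiple of $E_\cfk$ modulo the relations.

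So the $\chi$-part of the quotient is spanned by $E_\ffk$. It vanishes by \eqref{eq-refl} if $\chi$ is trivial on $\Fq^\times\times\ZZ/f\ZZ$, and by \eqref{eq-gk} if $\chi(v,d)=1$.

(2) The span is stable under translation by $\cG$. So it suffices to find, for each admissible $\chi$, an $x$ with $\sum_\cG\chi\cdot\partial e_{x,0}\ne0$. By \eqref{eq-partial}, this sum equals
$$
(1-\chi(v,d))\sum_{a\in(A/\nfk)^\times}\ \sum_{j\in\ZZ}\chi_1(a)u^j\,\one(ax,j).
$$
If $\ffk=1$, take $x=0$. Otherwise take $x=1/\ffk$. The double sum is then a positive multiple of $u^{-\deg\ffk}L(u,\chi_1)$, where $L(u,\chi_1)=\sum_{a\in A_+}\chi_1(a)u^{\deg a}$.

By Weil's theorem (see \cite[Chapter 9]{Ros02}), the only possible zero of $L(u,\chi_1)$ on the unit circle is the trivial zero $u=1$. It occurs only when $\chi_1|_{\Fq^\times}=1$. This case is excluded because $\chi$ is admissible.
\end{proof}

\subsection{Proofs of the main results}

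\subsubsection{Proof of Theorem \ref{thm-main}}

Choose a reduced family as in Lemma \ref{lem-reduce} for the irrational symbols occurring in $\mathbf a_1,\dots,\mathbf a_r$. Consider the exponent functions $e_{\epsilon x_i,s}$ with $(\epsilon,s)\ne(1,0)$. Add $\kappa(\nfk,f)$ functions $e_{x,s}$ with $x\in\nfk^{-1}A$ whose images under $\partial$ are linearly independent, as Lemma \ref{lem-rank}(2) allows.

By Theorem \ref{thm-indep}, their gamma products are algebraically independent. By \eqref{eq-dictionary}, these products are of the form $\Pi(\mathbf b_l)$ with $\mathbf b_l\in\cD$. Since $\cN\subset\ker\Pi$, the $\mathbf b_l$ are linearly independent modulo $\cN$.

By Lemma \ref{lem-rank}(1), the $\kappa(\nfk,f)$ elements $\mathbf b_l$ which lie in $\cD^{\rat}$ form a basis of $\cD^{\rat}/\cN^{\rat}$. The others are the $[\epsilon x_i,s]-[0,s]$. Hence the span of the $\mathbf b_l$ in $\cD/\cN$ contains every $\mathbf a_i$.

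Up to algebraic factors, the $\Pi(\mathbf a_i)$ are thus monomials with rational exponents in algebraically independent elements. Their transcendence degree is the rank of the matrix of exponents. This rank is the dimension of the span of the $\mathbf a_i$ in $\cD/\cN$.\qed

\subsubsection{Proof of Corollaries \ref{cor-irr} and \ref{cor-rat}}

The family in Corollary \ref{cor-irr} is reduced. Modulo $\ok^\times$, the value $\Gamma_v^{\geo}(x_i)$ is the gamma product of the indicator function of $\{x_i\}\times\ZZ$. When $q>2$, these indicator functions satisfy hypothesis (1) of Theorem \ref{thm-indep}. Apply that theorem to them, together with the $\kappa(\nfk,f)$ functions chosen above, for every $\nfk$ and $\ell$. This proves Corollary \ref{cor-irr}.

The proof of Theorem \ref{thm-main} shows that each admissible character occurs exactly once in $(\cD^{\rat}/\cN^{\rat})\otimes\CC$. This gives the first assertion of Corollary \ref{cor-rat}. By \eqref{eq-refl} at $x=0$, the value $\Gamma_v^{\geo}(x)$ is $\Pi(\sum_s[x,s])$. These elements span the part of $\cD^{\rat}$ invariant under $\ZZ/f\ZZ$, which gives the second assertion. Finally, averaging \eqref{eq-mult}--\eqref{eq-gk} over $\ZZ/f\ZZ$ yields the one-variable relations. So these span the invariant part of $\cN^{\rat}$.\qed

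\subsubsection{A criterion for algebraicity}

The following is an analog of the Koblitz-Ogus criterion for monomials in Euler's gamma values.

\begin{cor}\label{cor-criterion}
Let $e$ be a periodic exponent function supported on $S\cap k$. Then $\gamma(e)$ is algebraic if and only if $\partial e=0$. In particular, for $x\in\nfk^{-1}A\setminus A$, the value $\Gamma_v^{\geo}(x)$ is algebraic if and only if the set of $a\in(A/\nfk)^\times$ for which $\langle ax\rangle$ has leading coefficient $1$ is stable under multiplication by $v$.
\end{cor}

\begin{proof}
Translating the arguments by $A$, we may assume that $e$ lies in the rational span of the $e_{x,s}$ of Lemma \ref{lem-rank}(2), for some $\nfk$ and $\ell$. On this span, consider the linear maps $\partial$ and $e\mapsto\gamma(e)\bmod\ok^\times$. By Theorem \ref{thm-indep}, the kernel of the second is contained in the kernel of the first. By Lemma \ref{lem-rank} and \eqref{eq-dictionary}, the second has rank at most $\kappa(\nfk,f)$ and the first has rank at least $\kappa(\nfk,f)$. So the kernels agree. For the last assertion, take the indicator function of $\{x\}\times\ZZ$.
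\end{proof}

\begin{eg}
A remark in the introduction of \cite{CWY24} proposes that $\Gamma_v^{\geo}(x)$ is algebraic exactly when the denominator of $x$ divides $v-1$. There are further algebraic values, even for odd $q$. Take $q=3$, $v=\T+1$ and $x=1/(\T^2-\T)$. The set in Corollary \ref{cor-criterion} is $\{1,\T+1\}$, and $(\T+1)^2\equiv1\pmod{\T^2-\T}$. So $\Gamma_v^{\geo}(x)$ is algebraic, although $v-1=\T$.
\end{eg}

\subsubsection{Proof of Theorem \ref{thm-values}}

Take $S=\Fq^\times x$. Put $e_1(x,N):=y_N$ for $N\ge0$, and let $e_1$ be zero elsewhere. Then $\gamma(e_1)$ equals $\Pi_v^{\geo}(x,y)$ up to an algebraic factor. Here $\rho\le1$, so Proposition \ref{prop-base} applies at \emph{every} large multiple $n$ of $f_0$.

Suppose that $\gamma(e_1)$ is algebraic. By Propositions \ref{prop-aux} and \ref{prop-fibre}, a non-zero multiple of $e_1$, and hence $e_1$ itself, satisfies (I) and (II) for all large $n$. Consecutive intervals $I_n$ overlap, and together they cover all large integers.

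(1) Let $x\notin k$. By (I), $e_1(\epsilon x,N)$ is independent of $\epsilon$ and of large $N$. If $q>2$, taking $\epsilon\ne1$ shows that $y_N=0$ for large $N$, that is, $y\in\ZZ_{\ge0}$. If $q=2$, the digits are eventually constant, so $y\in\ZZ$.

Conversely, for $y\in\ZZ_{\ge0}$ the product is finite. For $q=2$ and a negative integer $y$, it differs by finitely many factors from $\Pi_v^{\geo}(x,-1)$. This value is algebraic by \eqref{eq-refl} at $x$ and at $0$.

(2) Let $x\in k$, and choose $\ell$ with $(v^\ell-1)x\in A$. Choose $a\in\Fq^\times$ such that $\langle ax\rangle$ has leading coefficient $1$. For $i\ge0$, let $j_i$ be the degree of $\langle av^{-i}x\rangle$. Put $\iota_i:=1$ if this element has leading coefficient $1$, and $\iota_i:=0$ otherwise. By (II), for all large $m$ and $0\le i<\ell$,
$$
\iota_i\,y_{m+j_i}=\iota_{i+1}\,y_{m+d+j_{i+1}} .
$$
We have $\iota_0=\iota_\ell=1$ and $j_0=j_\ell$. Chaining these $\ell$ equalities gives $y_N=y_{N+d\ell}$ for all large $N$. Hence $y\in\QQ$.\qed

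\end{document}
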